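\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\rm\bfseries{Remark}}[section]

\begin{document}

\title[Tilings and undecidability in Floer theory]
{Wang tilings and undecidability in Lagrangian Floer theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction.}

Fukaya, Oh, Ohta and Ono \cite{FOOO} attached a filtered
$A_\infty$-algebra to every relatively spin Lagrangian submanifold of a
closed symplectic manifold. In \cite{Can} they transfer it to the
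cohomology and to a Morse complex, and they recommend the first of these
models, the {\it canonical model}, for actual computation. Both models
have finite rank, but each structure constant is a power series in the
Novikov variable. The two basic questions of the theory, whether a
bounding cochain exists and whether Floer cohomology vanishes, depend on
the vanishing of such series. We show here that these series can record
the run of an arbitrary Turing machine. Hence no algorithm answers either
question. For Floer cohomology this holds already for two Lagrangian
spheres which meet at two points in a closed simply connected
$6$-manifold.

Let us recall some earlier work. Floer theory has been computed in many
classes of examples, for instance for toric fibers \cite{Tor}, and Sarkar
and Wang \cite{SW} found an algorithm for the hat version of Heegaard
Floer homology. In the opposite direction, Seidel \cite{Se} and McLean
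\cite{Mc} obtained undecidability results from symplectic homology of open
manifolds. These are the closest precedents known to us. They concern an
invariant of infinite rank, and their source is the triviality problem for
finitely presented groups. The invariants considered here have finite
rank, and the ambient manifold is closed and simply connected.

Our method is to make pseudo-holomorphic curves count tilings. Tilings are
carried by a branched surface, as in \cite{AP}, \cite{CGG}. In sections 2
and 3 we thicken such a surface to a $J$-convex domain. The convexity
comes from a large antilinear term in the normal Cauchy--Riemann operator.
Such terms were used to kill the kernel of this operator by Taubes
\cite{Ta}, Lee and Parker \cite{LP}, and Gerig and Wendl \cite{GW}. The
new point is that they allow a convex tube to split into two convex tubes.
In section 4 we determine the curves in the domain. In section 5 we embed
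the domain in a closed manifold in which all other curves have negative
index. This step refines the construction of symplectic caps by Lazarev
\cite{La} and by Conway and Etnyre \cite{CoE}.

For a finite set $\tau$ of Wang tiles, let $t(p,q)$ be the number of
tilings of the $p\times q$ rectangle with blank boundary (see section 2).
A {\it tiling series} of $\tau$ is a series
\[
Z(T)=\sum_{p,q\ge1}\epsilon_{p,q}\,4^{pq-1}\,t(p,q)\,T^{pq},
\qquad \epsilon_{p,q}=\pm1 .
\]
We use Novikov rings over $\Q$ and omit powers of the grading variable.

\smallskip\noindent
{\bf Theorem \ref{main}.}
{\it Let $\tau$ be a finite set of Wang tiles and let $n\ge3$ be odd. Each
of the following holds for some closed simply connected symplectic
$2n$-manifold $(M,\omega)$ and some tiling series $Z$ of $\tau$.

\noindent
(1) There are Lagrangian spheres $L_0,L_1\subset M$ meeting transversally
at two points $x_\pm$. Both are unobstructed, and the Floer coboundary
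operator is $\delta x_-=Z(T)x_+$, $\delta x_+=0$. The Floer cohomology
does not depend on the bounding cochains.

\noindent
(2) If $n\ge5$, there is a Lagrangian $L\cong S^1\times S^{n-1}$ in $M$
with a canonical model in which $\mathfrak m_0'(1)=Z(T)\,PD[S^1]$.

\noindent
(3) If $n\ge5$, the genus zero Gromov--Witten invariants $N_A$ without
insertions satisfy $\sum_{A\ne0}N_AT^{\omega(A)}=Z(T)$.

\noindent
In each case the class of $\omega$ relative to the union of the Lagrangian
submanifolds is integral.}

\smallskip\noindent
{\bf Theorem \ref{undec}.}
{\it Fix an odd $n\ge3$. Among closed simply connected symplectic
$2n$-manifolds and Lagrangian submanifolds satisfying this integrality
condition, no algorithm decides whether the Floer cohomology over
$\Lambda_{nov}$ of two Lagrangian spheres vanishes. If $n\ge5$, no
algorithm decides whether a Lagrangian $S^1\times S^{n-1}$ is
unobstructed, and none decides whether the quantum product equals the cup
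product.}

\smallskip
The manifold $M$ depends on $\tau$. We do not know whether a single
ambient manifold suffices, nor what happens in dimension $4$.

\section{Tilings and labelled coverings}

\head{2.1) Wang tiles.}

A Wang tile is a unit square with a color on each side. Tiles may be
translated but not rotated, and adjacent tiles must agree on their common
side. One color is called blank, and $t(p,q)$ counts the tilings of
$[0,p]\times[0,q]$ in which every boundary edge is blank. The following is
a standard form of Wang's construction \cite{Wa}.

\begin{lem}\label{wang}
From a Turing machine one can compute a set of tiles such that $t(p,q)=0$
for $p\neq q$, and such that some $t(p,p)$ is nonzero if and only if the
machine halts on the empty tape.
\end{lem}

Here the rows are the successive configurations of the machine on a
one-sided tape. The bottom row is forced to be the initial configuration,
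a halting configuration is copied upwards, and the top row must be
halting. A diagonal signal joining two opposite corners forces $p=q$.

\head{2.2) Coverings of the pillowcase.}

Let $P$ be the oriented sphere obtained by gluing two squares $Q_+,Q_-$
along their boundaries. It has two horizontal edges, two vertical edges
and four vertices. Fix a vertex $v_0$. A {\it label} of $Q_\pm$ consists
of the following.
\begin{itemize}
\item A layer, which is {\it front} or {\it back}.
\item Names east, north, west, south for the edges, with north and south
horizontal. They run counterclockwise around the square in the front layer
and clockwise in the back layer.
\item A set of edges called {\it seams}. A vertex where two seams meet is
a {\it corner}. If there is a southwest corner, it must be $v_0$.
\item In the front layer, a tile of $\tau$ which is blank on the seams.
\end{itemize}
Labels of $Q_+$ and $Q_-$ {\it match} at an edge $e$ if the following
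hold.
\begin{itemize}
\item They have the same seams among $e$ and the two edges adjacent to
$e$, and they give the same names to these two edges.
\item Their layers differ if and only if $e$ is a seam.
\item If both are front, their tiles have the same color on $e$.
\end{itemize}
Thus $e$ gets the same name twice if it is a seam, and opposite names
otherwise.

A label of a vertex $v$ is one of the words {\it root}, {\it corner},
{\it regular}. The word that matches a label of $Q_-$ is root if $v$ is
its southwest corner, corner if $v$ is another corner, and regular
otherwise.

A {\it labelled covering} is a covering of $P$ by a sphere, branched only
over the vertices, with matching labels on its squares and vertices. We
require local degree $2$ at regular vertices, local degree $1$ at the
other vertices, and exactly one root.

\begin{lem}\label{cover}
Isomorphism classes of labelled coverings correspond bijectively to
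tilings of rectangles with blank boundary. For a $p\times q$ rectangle the
underlying covering and its root depend only on $(p,q)$. The covering has
degree $pq$ and $2pq-2$ regular vertices.
\end{lem}

\begin{proof}
All squares around a vertex agree on whether it is a corner, and of which
kind. Start from the front square at the root. The step to the east across
an edge which is not a seam is injective, and the starting square is not
in its image. So we reach a seam after finitely many squares, say $p$.
Similarly we find $q$ squares to the north. Steps to the east and north
commute, since regular vertices have valency $4$, and each step preserves
the seams parallel to it. We obtain a $p\times q$ rectangle of front
squares bounded by seams. Its squares are distinct, because their
distances to the west and south seams determine their positions.

The back square at the root gives a second rectangle. Crossing a seam
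commutes with moving along it. Hence the two rectangles are glued along
their entire south and west sides. The southeast and northwest corners
have valency $2$, so the east and north sides are glued as well. Thus the
sphere is the double of a tiled rectangle.

Conversely, the double of a rectangle is the quotient of $\R^2$ by
$2p\Z\oplus2q\Z$ and $-1$, and $P$ is the case $p=q=1$. There is a unique
orientation preserving map to $P$ taking squares to squares, horizontal
edges to horizontal edges, and the southwest corner to $v_0$. The double
has $2pq$ squares and $2pq+2$ vertices.
\end{proof}

\head{2.3) Walls and sheets.}

Let $B_\pm\subset P$ be the disc obtained by pushing $\partial Q_\pm$
slightly outwards near the midpoints of the edges and inwards elsewhere.
For each vertex $v$, choose a small disc $B_v\ni v$ which misses $B_+$ and
overlaps $B_-$ near $v$. The $B_v$ are disjoint.

Replace the boundary of each of these six discs by several nearby nested
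circles, called {\it walls}. We take enough of them to encode the labels
of the corresponding square or vertex by strings of signs, with one sign
for each wall. The walls of $B_+$ and of the $B_v$ form family $1$, and
those of $B_-$ form family $2$. Walls of the same family are disjoint.

A {\it sheet} over a component of the complement of the walls is a choice
of sign for every wall enclosing that component. Over the component
containing the midpoint of an edge, a sheet is a pair of strings. We call
it {\it forbidden} unless the strings are labels matching at that edge. We
define forbidden sheets over the innermost component in $B_v\cap B_-$ in
the same way.

Let $\Omega_v$ be the component containing $v$, and choose a disc
$\Delta_v\subset\Omega_v$ around $v$. The {\it root sheet} is the sheet
over $\Omega_{v_0}$ with label root.

We treat three cases $j=0,1,2$ together. Choose $j$ discs in
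$\Omega_{v_0}\setminus\Delta_{v_0}$, with boundaries $\gamma_i$,
$0\le i<j$. If $j=2$, the two circles cross at two points. Let $R$ be the
union of these discs, and orient $\gamma_i$ as the boundary of the
exterior of its disc.

Finally, choose a metric on $P$ which is flat near the walls, the
$\partial\Delta_v$ and the $\gamma_i$, and for which these circles are
geodesics crossing at right angles. By Gauss--Bonnet, the total curvature
of $P\setminus R$ is $2\pi\chi_j$, where
\[
\chi_0=2,\qquad \chi_1=1,\qquad \chi_2=1/2 .
\]

\section{The $J$-convex domain associated to a set of tiles}

Write $n=2r+1$ and $d^c\varphi=-d\varphi\circ J$. A $2$-form is
{\it positive}, resp.\ {\it semipositive}, if its value on $(v,Jv)$ is
positive, resp.\ nonnegative, for all $v\ne0$. The Levi form
$dd^c\varphi(v,Jv)$ is the Laplacian of $\varphi$ along a $J$-holomorphic
disc tangent to $v$. We abbreviate plurisubharmonic to psh.

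Our manifolds are locally fibered over surfaces, and we use the following
consequence of compactness twice.

\smallskip\noindent
$(*)$ \ Suppose that $\sigma_1$ is semipositive, and positive on
nonvertical vectors, and that $\sigma_2$ is positive on vertical vectors.
Then $\sigma_1+\varepsilon\sigma_2$ is positive on a given compact set for
all small $\varepsilon>0$.

\head{3.1) The linear model.}

Let $\Sigma$ be an oriented Riemannian surface with canonical bundle $K$,
and let $\LL$ be a Hermitian line bundle with a unitary connection. Put
$E=\LL\oplus(K\otimes\LL^{-1})$. In an oriented orthonormal frame
$e_1,e_2$, identify $b\in K\otimes\LL^{-1}$ with $b(e_1)$ and set
\[
\DD(a,b)=\bigl((\nabla_1+i\nabla_2)a-\bar b,\
(\nabla_1+i\nabla_2)b-\bar a\bigr).
\]
This defines a real linear Cauchy--Riemann operator on $E$, independent of
the frame, and hence one on $E^r$. The total space of $E^r$ has a unique
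almost complex structure $J$ which is standard on the fibers, makes the
projection holomorphic, and makes the graph of $\xi$ complex exactly where
$\DD\xi=0$. Translation by a local solution preserves $J$.

Applying $\nabla_1-i\nabla_2$ to the equation $\DD\xi=\zeta$ gives
\begin{equation}\label{weitz}
-\nabla^*\nabla\xi=\xi+\mathcal R\xi+O(|\zeta|+|\nabla\zeta|),
\end{equation}
where $\mathcal R$ is linear in the curvatures of $\Sigma$ and $\LL$. We
will arrange $|\mathcal R|\le1/2$. Then $|\xi|^2$ is psh, and strictly psh
off the zero section. Where $\Sigma$ and $\LL$ are flat, solutions satisfy
$\Delta\xi=\xi$. There, any function of $\xi$ in a parallel frame with
positive definite Hessian and minimum at $0$ is strictly psh off the zero
section.

If $\Sigma$ is flat and $\LL=K^{1/2}$, put $\xi_1=(a+b)/\sqrt2$ and
$\xi_2=(a-b)/(i\sqrt2)$. In an isometric coordinate $z=x+iy$ and the frame
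$\sqrt{dz}$, the equation becomes two copies of
\begin{equation}\label{flat}
(\partial_x+i\partial_y)\xi=\bar\xi .
\end{equation}

\head{3.2) Splitting a tube.}

Give $\C^2\ni(z,\xi)$ the structure $J$ defined by (\ref{flat}), and note
that $\xi=\pm e^x$ are solutions. Let
$\square=\{|\re\xi|\le1,\ |\im\xi|\le1\}$.

\begin{lem}\label{split}
There are a closed set $G\subset\C^2$ with bounded fibers and a smooth
function $\varphi\ge0$ on $G$, both invariant under translations in $y$
and under $\xi\mapsto-\xi$, with the following properties.

\noindent
(1) For $x\ll0$, $G=\{\xi\in\square\}$ and $\varphi=\varphi_0(\xi)$. For
$x\ge1$, $G$ is the disjoint union of the sets
$\{\xi\mp e^x\in\square\}$, on which $\varphi=\varphi_0(\xi\mp e^x)$. Here
$\varphi_0\geq0$ is a convex function on $\C$ which vanishes near $0$ and
is invariant under multiplication by $i$.

\noindent
(2) $\varphi\ge2$ on $\partial G$.

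\noindent
(3) $\varphi$ is psh, and its Levi form is positive on nonvertical vectors
wherever $\varphi>0$.

\noindent
(4) For some $\varepsilon_0>0$, the sets
$\{|\xi\mp e^x|\le\varepsilon_0\}$ lie in $\varphi^{-1}(0)$.
\end{lem}

\begin{proof}
Let $k(x)=1+\lambda(x)e^x$, where $\lambda$ is a cutoff function equal to
$0$ for $x\ll0$ and to $1$ for $x\ge-1$. If $\lambda'$ is supported far
enough to the left, then $k-k''\ge1/2$. Put $g(x)=(e^{4x}+x-\frac12)/200$.
Let $G$ be the set where the six functions
\[
\pm\im\xi-1,\qquad \pm\re\xi-k(x),\qquad e^x-1-|\re\xi|,\qquad
g(x)-\re(\xi^2)
\]
are nonpositive, the last one being used only for $x\le1$.

Put $\delta_0=1/2000$. Choose a smooth convex function $h$ with $h=0$ on
$(-\infty,-\delta_0]$, $h'>0$ elsewhere, $h(0)=2$, and $h''\ge Ch'$ on
$[-\delta_0,0]$, where $C$ is fixed below. Let $\varphi$ be the sum of
$h(\rho)$ over the six functions $\rho$.

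This sum is smooth on $G$. Indeed, near $x=1$ we have $\re(\xi^2)>1$ and
$g<0.3$ on $G$, so the last term vanishes there. A point of $G$ with
$\re\xi=0$ has $x\le0$ and $g(x)\le0$, hence $x<-0.1$, so the fifth term
vanishes near it. Properties (1) and (2) are clear. For (4), along
$\xi=\pm e^x$ the first five functions are at most $-1/2$. The last is
less than $-0.004$, because $g<-0.004$ for $x\le-1/2$, and
$g<0.3<0.36<e^{2x}$ for $-1/2\le x\le1$.

For (3) it suffices to consider each $\rho$ on the part of $G$ where
$\rho\ge-\delta_0$. Let $(z(w),\xi(w))$ be a $J$-holomorphic disc, with
$w=w_1+iw_2$ chosen so that $\ell=z'(0)$ is real. Put
$\partial=\partial_{w_1}-i\partial_{w_2}$. At $w=0$ we have
$\partial\bar\xi=\ell\xi$ and $\Delta\xi=\ell^2\xi$. For the first five
functions this gives $\Delta\rho\ge\ell^2(\rho+1/2)$, which is enough. For
the last one,
\[
\partial\rho=\ell g'-\xi\,\partial\xi-\ell|\xi|^2,\qquad
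\Delta\rho=\ell^2g''-2\ell^2\re(\xi^2)-2\ell\re(\bar\xi\,\partial\xi).
\]
Writing $\xi=|\xi|e^{i\vartheta}$ and eliminating $\partial\xi$, we get
\[
\Delta\rho=\ell^2(g''-2g'\cos2\vartheta)
+2\ell\re(e^{-2i\vartheta}\partial\rho).
\]
At $\xi=0$ any $\vartheta$ may be used. If $\cos2\vartheta\le0$, the first
bracket is at least $g''>0$. If $\cos2\vartheta>0$, then
$g\ge\rho\ge-\delta_0$, so $e^{4x}\ge0.4$, and the bracket is at least
$g''-2g'=(8e^{4x}-2)/200>0$. Since $g\ge-1-\delta_0$, the variable $x$
ranges over a compact interval. So the bracket has a lower bound $c_0>0$.
With $C=2/c_0$ we conclude that
\[
\Delta h(\rho)\ge h'(\rho)\bigl(c_0\ell^2-2|\ell||\partial\rho|
+C|\partial\rho|^2\bigr)\ge\tfrac12c_0h'(\rho)\ell^2. \qedhere
\]
\end{proof}

\head{3.3) Construction of the domain.}

Let $N$ be a thin flat neighborhood of the union of the walls. On the
collar of a wall or of $\partial\Delta_v$, we use a coordinate $z$ whose
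real part is the signed distance, increasing into the enclosed disc.

The walls are independent in $H_1(N;\Z/2)$. So we can choose $K^{1/2}$ on
$N$ such that $\sqrt{dz}$ is single valued along every wall. Near
$\partial\Delta_v$ we choose $K^{1/2}$ such that $\sqrt{dz}$ changes sign.
Choose $\LL$ on $P$ equal to $K^{1/2}$ on these sets, and equal to the
trivial flat bundle near the $\gamma_i$.

Let $\widetilde\Delta_v\to\Delta_v$ be the double covering branched at
$v$. We equip it with the pullback of $\LL$ and with a smooth conformal
metric, invariant under the involution, which is the pullback metric
outside a small neighborhood of the branch point.

Now multiply all metrics by a large constant. Curvatures become as small,
and collars as wide, as we wish. We define a function $\Phi$ and its
domain over the various parts of $P$, and glue the sets $\{\Phi<1\}$.

\head{Step 1.} \ Near the walls.

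For $\alpha=1,2$ we define $Y_\alpha\to N$. Over the collar of a wall of
family $\alpha$, take one copy of $G$ for each choice of signs for the
walls of that family which enclose it. Elsewhere, take one copy of the
bundle with fiber $\square\subset K^{1/2}$ for each choice of signs for
the enclosing walls of that family. We define $\square$ using coordinates
in which the walls of family $\alpha$ are parallel to the $y$-axis and the
other walls to the $x$-axis. This determines $\sqrt{dz}$ up to a power of
$i$, so $\square$ and $\varphi_0$ are well defined.

Glue the two inner ends of $G$ to the copies with signs $\pm$ by
$\xi\mapsto\xi\mp e^x$. We obtain a function $\varphi_\alpha$ on
$Y_\alpha$. A partition of unity in $x$ also gives a function
$f_\alpha\ge0$ which equals $|\xi|^2$ on the $\square$-bundles and has the
Hessian of $|\xi|^2$ on every fiber.

On $Y_1\times_NY_2\times_NE^{r-1}$, with last coordinate $\xi'$, put
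\[
\Phi_0=\varphi_1+\varphi_2+|\xi'|^2,\qquad
\Phi=\Phi_0+\varepsilon(f_1+f_2+|\xi'|^2).
\]
By Lemma \ref{split} and $(*)$, we can choose $\varepsilon$ so that
$\Phi-\Phi_0<1/4$ on $\{\Phi_0\le1\}$ and $\Phi$ is strictly psh on
$\{1/4\le\Phi_0\le1\}$. The ends of $G$ are translation invariant, so
$\varepsilon$ does not depend on the width of the collars.

\head{Step 2.} \ Away from the walls.

Beyond a fixed distance from the walls, Step 1 gives one subset of $E^r$
for each sheet. On it $\Phi$ is a fixed function of $\xi$ with positive
definite Hessian and minimum $0$ at the origin. Inside $N$, we pass from
this function to $|\xi|^2$ by a slowly varying convex combination. By 3.1
the result is strictly psh on $\{1/2\le\Phi\le1\}$. Over the rest of $P$
we take a copy of $E^r$ for each sheet, with $\Phi=|\xi|^2$.

\head{Step 3.} \ Regular vertices.

We modify the sheet over $\Omega_v$ with label regular. In the collar of
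$\partial\Delta_v$, return to the convex function of Step 2, and then
insert $G$ in the variable $\xi_1$ as in Step 1. This is possible because
$G$ is invariant under $\xi\mapsto-\xi$. The two inner ends are exchanged
along the circle. So they form one $\square$-bundle over the connected
double covering of an annulus. We continue it by $E^r$ over
$\widetilde\Delta_v$, as in Step 2.

\head{Step 4.} \ Punctures.

We puncture every forbidden sheet, and we puncture the root sheet over
each component of $R\setminus\bigcup\gamma_i$. This means that we remove
one fiber $\{z=0\}$ in the part where $\Phi=|\xi|^2$, and add to $\Phi$ a
function $\psi(-\log|z|)$ supported near that fiber. Here $\psi\ge0$ is
convex, tends to $+\infty$, and satisfies $\psi''>0$ where $\psi>0$.

\smallskip
The function $\Phi$ is strictly psh on $\{1/2\le\Phi<1\}$, and it is
strictly psh on every fiber. Choose a regular value $c\in(1/2,1)$ and put
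$X=\{\Phi\le c\}$. This is a compact almost complex $2n$-manifold with a
holomorphic map $\pi:X\to P$. It is locally fibered over $P$ or over
$\widetilde\Delta_v$, which we call the local bases. Let $\TT$ be the
pullback of their tangent bundles, with the Levi-Civita connection. Since
$\det E=K$, we have $K_X=\TT^{r-1}$.

\head{3.4) Boundary conditions and $2$-forms.}

Over $\gamma_i$ define $F=\{(a,b):b(\dot\gamma_i)=\bar a\}\subset E$,
where $\dot\gamma_i$ is the unit tangent. Let
$L_i'\cong S^1\times D^{n-1}$ be the part of $F^r$ in the root sheet of
$X$, and put $L'=\bigcup L_i'$.

Suppose that $\dot\gamma_i=\partial_x$, $\DD(a,b)=0$, and $b=\bar a$ on
$\gamma_i$. Then on $\gamma_i$
\begin{equation}\label{neu}
\partial_y(|a|^2+|b|^2)=2\re\bigl(i(\bar aa_x+a\bar a_x-2|a|^2)\bigr)=0 .
\end{equation}
Since $F$ is Lagrangian in each fiber, it follows that $d^c\Phi$ vanishes
on $L_i'$.

Rotating $\dot\gamma_i$ by an angle $\vartheta$ replaces $F$ by
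$e^{-i\vartheta/2}F$. Hence, for $j=2$, the submanifolds $L_0'$ and $L_1'$
meet transversally at two points. Also $\det F\subset K$ is parallel along
$\gamma_i$. So the real line in $K_X$ determined by $TL_i'$ is parallel
along $L_i'$.

For $u\in H_2(X,L')$, let $\deg(u)$ be the degree of $\pi_*u$ over
$P\setminus R$. Let $d(u)$ be the degree over $\Omega_{v_0}\setminus R$ of
the part of $u$ in the root sheet.

\begin{lem}\label{euler}
The Chern form of $\TT$ has integral $\chi_j\,d(u)$ on $u$.
\end{lem}

\begin{proof}
The part of $u$ over the interior of $B_\pm$ or $B_v$ with a given string
of signs has a degree, which we call the multiplicity of the string. Pairs
of strings have multiplicities over the overlaps in the same way. Summing
over one member of the pair gives the multiplicity of the other. Punctured
sheets have multiplicity zero. So only labels occur, and across each edge
the labels of $Q_+$ are paired, with multiplicity, with matching labels of
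$Q_-$.

Consider the labels of both squares whose south edge is a seam. Those with
no east seam are paired with those with no west seam. Hence southeast and
southwest corners have the same total multiplicity. In the same way all
four kinds of corner have the same total multiplicity. The pairing across
the horizontal seam shows that half of each total comes from $Q_-$. The
root has multiplicity $d=d(u)$, so the nonregular vertices have total
multiplicity $4d$.

The degrees over the four vertices add up to $4\deg(u)$. Therefore the
degrees of $u$ over the discs $\widetilde\Delta_v$ add up to
$2\deg(u)-2d$. The Chern form of $T\widetilde\Delta_v$ has integral $1$,
while the form pulled back from $P$ has integral $2$. Finally, $\pi_*u$
has degree $\deg(u)-d$ over $R$. The integral in question is thus
\[
2\deg(u)-(2-\chi_j)d-(2\deg(u)-2d)=\chi_jd. \qedhere
\]
\end{proof}

We need three further objects on $X$. Let $\beta$ be the pullback to the
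root sheet of a bump form of integral $1$ on $\Omega_{v_0}\setminus R$. It
is semipositive and represents $d$. By Lemma \ref{euler} we can change the
connection on $K_X$, away from $L'$, so that its Chern form becomes the
semipositive form $(r-1)\chi_j\beta$.

Next let $\varpi$ be an area form on $P$ of integral $1$. The form
$\pi^*\varpi+(\int_R\varpi)\beta$ represents $\deg$. Add an exact form,
pulled back from a neighborhood of the branch point in each
$\widetilde\Delta_v$, to make it positive on all nonvertical vectors. Then
add a small multiple of $dd^c\Phi$. By $(*)$ we get a closed positive form
$\sigma$ which vanishes on $L'$ and represents $\deg\in H^2(X,L';\Z)$.

Finally put $\theta=d^c(h_1(\Phi))$, where $h_1$ is convex, is constant on
$[0,1/2]$, and has slope $1$ near $c$. Then $d\theta$ is semipositive and
$\theta|_{L'}=0$. Near $\partial X$ the form $d\theta$ is positive and the
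Liouville field points outwards. So $\partial X$ is a contact manifold,
and the $\partial L_i'$ are disjoint Legendrian submanifolds.

\section{Pseudo-holomorphic curves in the domain}

By a {\it curve} we mean a nonconstant $J$-holomorphic sphere, a
nonconstant $J$-holomorphic disc with boundary on one of the Lagrangian
submanifolds, or a nonconstant $J$-holomorphic strip of finite energy
between the two. Curves are taken up to reparametrization. Signs are
defined using spin structures on the $L_i'$.

\begin{prop}\label{curves}
(1) Every curve in $X$ is a sphere if $j=0$, a disc if $j=1$, and a strip
if $j=2$. It has $d\ge1$. If $j=2$, it has $d=1$ and runs from $x_-$ to
$x_+$, for a suitable naming of the two intersection points.

\noindent
(2) The curves with $d=1$ are regular and have expected dimension $0$.
Each determines a tiling of a rectangle. A tiling of the $p\times q$
rectangle comes from exactly $4^{pq-1}$ curves. These have $\deg=pq$, and
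their sign depends only on $(p,q)$.
\end{prop}

\begin{proof}
{\bf Step 1.} \ Proof of (1).

Let $u$ be a curve with domain $\Sigma$. On a fiber, $dd^c\Phi$ is
positive and its primitive vanishes on $L'$. So $\pi\circ u$ is
nonconstant. If $\Sigma$ is a sphere or a disc, we pull back the metrics
of the local bases. Gauss--Bonnet and Lemma \ref{euler} give
\begin{equation}\label{gb}
\chi_j\,d(u)=\chi(\Sigma)+b(u).
\end{equation}
Here $b(u)\ge0$ counts the branch points over the local bases, those on
the boundary with weight $1/2$. In particular $d(u)\ge1$.

The degree of $u$ in the root sheet can jump only across the image of
$\partial\Sigma$, and it vanishes on each component of
$R\setminus\bigcup\gamma_i$. This excludes spheres for $j\ge1$ and discs
for $j=2$.

Let $u$ be a strip. Since $\pi\circ u$ is open, its part in the root sheet
avoids the interior of $R$, and $d(u)\ge1$. At a crossing of $\gamma_0$
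and $\gamma_1$, only one quadrant lies outside $R$. By openness and the
reflection principle, no interior or boundary point of this part of $u$
maps to the crossing, and an end converging to it covers that quadrant
once. So exactly $d(u)$ ends converge to each crossing, and $d(u)=1$. The
direction of the strip is determined by the orientation of $P\setminus R$.
Formula (\ref{gb}) now holds with $1/2$ in place of $\chi(\Sigma)$,
because there are two right angles.

\head{Step 2.} \ From curves to coverings.

Suppose $d(u)=1$. Then $b(u)=0$, and $\partial\Sigma$ covers $\partial R$
once. Gluing a copy of $R$ to $\Sigma$, we get a branched covering of $P$
by a sphere. The signs read off from $u$ are constant on each component of
the preimage of the interior of $B_\pm$ or $B_v$. They form matching
labels, because $u$ avoids the punctures. As $u$ is unbranched over the
local bases, the local degree over $P$ is $2$ at regular vertices and $1$
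elsewhere.

Thus $u$ determines a labelled covering and, at each regular vertex, one
of the two lifts to $\widetilde\Delta_v$. A labelled covering has no
automorphisms, since the root is unique and unramified. By Lemma
\ref{cover}, there are $2^{2pq-2}$ such data for each tiling.

\head{Step 3.} \ From coverings to curves.

Fix such data. They give $\Sigma$ a metric and a bundle $\LL$, which
depend only on $(p,q)$. Consider $\DD$ on $E^r\to\Sigma$ with boundary
condition $F^r$, and with decay at the ends if $j=2$.

This operator has index $0$. On the sphere, $E$ contributes
$4+2\deg K=0$. On the disc, $(E,F)$ has the Maslov index $-2$ of the
cotangent bundle, and contributes $2-2=0$. The index on a strip is
computed by closing up the boundary condition at each end by the short
clockwise rotation. Here that rotation is $e^{-i\vartheta/2}F$,
$0\le\vartheta\le\pi/2$, which is the boundary condition for a rounded
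corner. So the index is that of the disc.

Let $\DD\xi=\zeta$, where $\zeta$ vanishes near $\partial\Sigma$ and the
ends. By (\ref{neu}), $|\xi|^2$ satisfies the Neumann condition. Its
Laplacian is therefore nonpositive at a maximum, even on the boundary.
Then (\ref{weitz}) gives
\begin{equation}\label{est}
\|\xi\|_{C^0}\le C_1\|\zeta\|_{C^1},
\end{equation}
where $C_1$ depends neither on the covering nor on the scale of the
metric. In particular $\DD$ is injective, hence invertible.

Define $u_0:\Sigma\to X$ as follows. Away from the collars it is the zero
section of the prescribed sheet. In the collar of a wall of family
$\alpha$, put $\xi_\alpha=\pm\lambda_1(x)e^x$ with the prescribed sign,
where $\lambda_1$ cuts off near the outer end of the collar. Do the same
with $\xi_1$ at the circles $\partial\Delta_v$ around regular vertices,
where the sign is given by the lift.

The charts of $X$ are glued by translations by solutions. So the curves
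with the given data are exactly the maps $u_0+\xi$ which lie in $X$ and
satisfy $\DD\xi=\zeta$, where $-\zeta$ is the error caused by $\lambda_1$.
This equation has a unique solution. The $C^1$-norm of $\zeta$ is
exponentially small in the width of the collars. By (\ref{est}) and Lemma
\ref{split} (4), we have $\Phi(u_0+\xi)<1/2$ once the scale in 3.3 is
large. One scale works for all coverings. Hence there is exactly one curve
with the given data.

The linearized operator of this curve is the direct sum of the standard
operator on $T\Sigma$ and of $\DD$. So the curve is regular, of expected
dimension $0$. Its sign is determined by this operator and by the spin
structure on the boundary condition $T\gamma_i\oplus F^r$. Both depend
only on $(p,q)$.
\end{proof}

\section{Closed symplectic manifolds containing the domain}

We first close up the Lagrangian submanifolds. Along
$\partial L_i'\cong S^1\times S^{n-2}$, attach a generalized Weinstein
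handle \cite{EGL}, that is, the disc cotangent bundle of a manifold with
this boundary. We use $S^1\times D^{n-1}$ if $j=1$, and
$D^2\times S^{n-2}$ if $j=2$. We obtain a manifold $X^+\supset X$ with
contact boundary, an extension of $\theta$, and closed submanifolds
$L_i\supset L_i'$ on which $\theta$ vanishes. Put $L=\bigcup L_i$. Then
$L\cong S^1\times S^{n-1}$ for $j=1$, and $L_i\cong S^n$ for $j=2$.

Extend $J$ so that $d\theta$ is positive outside $X$. Extend the
connection on $K_X$ so that the real line determined by $TL_i$ remains
parallel. Since $X^+$ deformation retracts to $X\cup L$, we have
$H^2(X^+,L)=H^2(X,L')$. So $\sigma$ extends to a closed form which
vanishes on $L$ and has integral relative class, still denoted by $\deg$.

\begin{prop}\label{cap}
There are a closed simply connected almost complex manifold
$(M,J)\supset(X^+,J)$, a closed $2$-form $\eta$, an integer $\kappa\ge n$,
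and a connection on $K_M$ with Chern form $\nu$, with the following
properties.

\noindent
(1) The class $\deg\in H^2(X^+;\Z)$ extends over $M$.

\noindent
(2) $\eta=d\theta$ on $X^+$, and $(\eta,\theta)$ represents an integral
class in $H^2(M,X^+)$.

\noindent
(3) On $X^+$ the connection is the given one minus $2\pi i\kappa\theta$,
so its Chern form is increased by $\kappa\,d\theta$.

\noindent
(4) $\eta$ and $\nu-n\eta$ are positive on the closure of $M\setminus X$.
\end{prop}

We use three known results on $2n$-manifolds with $n\ge3$.
\begin{itemize}
\item[(E)] An almost complex cobordism with handles of index at most $n$
has a Weinstein structure in its homotopy class, extending a given
compatible contact structure on its negative boundary. A Weinstein domain
can be deformed to a Stein domain. This is due to Eliashberg
\cite[Chapter 13]{CE}.
\item[(B)] Two stably equivalent almost contact structures on a closed
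connected $(2n-1)$-manifold differ by connected sum with a Stein fillable
structure on $S^{2n-1}$ \cite[\S2.3]{BCS}.
\item[(L)] Two almost contactomorphic contact manifolds are the negative
boundaries of smoothly trivial Weinstein cobordisms with contactomorphic
positive boundaries \cite[\S1.2]{La}.
\end{itemize}

\begin{proof}
{\bf Step 1.} \ A Stein fillable boundary.

We attach a Weinstein cobordism to $X^+$ to obtain $X^{++}$ with two
properties. The class $\deg$ extends over $X^{++}$, and $\partial X^{++}$
is the contact boundary of a Stein domain $W$ for which
$H^2(W;\Z)\to H^2(\partial W;\Z)$ is onto. By (E) and (L), it is enough to
find an almost complex filling $W$ with handles of index at most $n$ and
with this surjectivity.

Let $n\ge5$. Since $\Omega^U_{2n-1}(\C P^\infty)=0$, the manifold
$\partial X^+$ can be capped off by a connected stably complex manifold
over which $\deg$ extends. Decompose this cap into handles, starting from
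$\partial X^+$. On the handles of index less than $n$, the stable complex
structure comes from an almost complex structure extending the given one.
We attach these handles by (E). The remaining handles, turned upside down
and given the opposite stable complex structure, form a filling of the new
boundary with handles of index at most $n$. It is almost complex, and it
induces the right almost contact structure stably. By (B), a boundary
connected sum corrects the unstable discrepancy. Surjectivity on $H^2$ is
automatic for $n\ge5$.

Let $n=3$. Then $K_X$ is trivial, compatibly with the real lines along the
oriented $L_i'$, so $c_1(X^+)=0$. Attach Weinstein handles of index $1$
and $2$ to make the boundary $Y$ connected and simply connected, with
framings that keep $c_1=0$. Every class of degree $2$ extends over these
handles. By Smale \cite{Sm}, $Y$ is the connected sum of a spin rational
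homology sphere $Y_0$ and copies of $S^2\times S^3$. Since
$\Omega_5^{Spin}=0$, surgery gives a $2$-connected manifold bounded by
$Y_0$. It is parallelizable and has handles of index at most $3$. Let $W$
be its boundary connected sum with copies of $S^2\times D^4$. Then
$H^2(W)\to H^2(Y)$ is onto. As $H^2(Y)$ is torsion free, almost contact
structures on the oriented manifold $Y$ are determined by $c_1$. So $W$ is
the required filling.

\head{Step 2.} \ A projective manifold containing $W$.

This is a variant of the algebraic approximation in \cite{DLS} and
\cite{LM}, with control of $H^2$ and $\pi_1$. Write $W=\{\phi\le0\}$,
where $\phi$ is a strictly psh exhaustion of a Stein manifold
$\widehat W$, properly embedded in some $\C^m$. Choose a holomorphic line
bundle on $\widehat W$ whose Chern class restricts to $\deg$ on
$\partial W$.

This line bundle and the normal bundle of $\widehat W$ are direct summands
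of trivial bundles. So each is pulled back from the tautological bundle on
a variety of pairs of complementary subspaces. Such a variety is the
complement of an ample divisor in a product of two Grassmannians.

Let $\overline A$ be the product of $\C P^m$ and these four Grassmannians.
We have embedded $\widehat W$ properly in an affine variety
$A=\{s\ne0\}\subset\overline A$, where $s$ is a section of an ample line
bundle $H$. The line bundle extends over $\overline A$. The normal bundle
of $\widehat W$ in $A$ is the restriction of an algebraic bundle
$\mathcal N$ on $\overline A$, namely the sum of a tautological bundle and
the tangent bundles of the Grassmannians.

By Cartan's Theorem B, some holomorphic section of $\mathcal N|_A$
vanishes transversally along $\widehat W$. Approximate it on a large
compact set by $s_1/s^l$, where
$s_1\in H^0(\overline A,\mathcal N\otimes H^l)$. For large $l$ this bundle
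is globally generated and Griffiths positive, and we may assume that
$V=s_1^{-1}(0)$ is smooth of dimension $n$.

We use the argument of \cite{Gr} to see that $V$ is simply connected. The
Levi form of $\log|s_1|^2$ is negative on the subspace where
$\nabla s_1\in\C s_1$, which has dimension at least $n+1$. So
$\overline A$ is obtained from a neighborhood of $V$ by attaching cells of
dimension at least $n+1$, and $\overline A$ is simply connected.

Put $\Psi=-\frac1{4\pi}\log|s|^2$ for a positively curved metric on $H$,
and fix $c'>\max_W\Psi$. The approximation can be chosen so that $V$
contains a small perturbation of $\widehat W\cap\{\Psi<c'+1\}$, on which
$\phi$ is still strictly psh. On this subset of $V$, replace $\Psi$ by a
regularized maximum of $\Psi$ and $c'+\varepsilon'\phi$, with
$\varepsilon'>0$ small. This defines a metric on $H|_V$ with positive
Chern form $\eta_V$. The primitive $d^c\Psi$ of $\eta_V$ makes the
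perturbed copy of $W$ a Liouville domain. By Gray's theorem its contact
boundary is unchanged.

Replace $H$ by a power and add a piece of the symplectization to $X^{++}$.
We can then identify collars of $\partial X^{++}$ and $\partial W$ so that
$\theta=d^c\Psi$. Extend $J$ over $X^{++}$, keeping $d\theta$ positive
outside $X$, so that it agrees on the collar with the complex structure of
$V$.

\head{Step 3.} \ A branched double covering.

Fix a connection on $K_V$. Extend it from the collar over $X^{++}$ so that
it is the given connection on $X^+$. Denote the Chern forms on both
manifolds by $\nu_0$. Choose $\kappa\geq n$ so large that $H^{2\kappa}$ is
very ample, $\nu_0+(\kappa-n)\eta_V$ is positive on $V$, and
$\nu_0+(\kappa-n)d\theta$ is positive on the closure of
$X^{++}\setminus X$.

Let $s_2$ be a generic section of $H^{2\kappa}$ close to $s^{2\kappa}$.
Let $\varrho:V'\to V$ be the double covering
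$\{w^2=s_2\}\subset H^\kappa$. Its ramification divisor is ample in $V'$
and is isomorphic to an ample divisor in $V$. So $V'$ is simply connected
by the Lefschetz theorem. Over $W$ there are two copies of $W$. We take
the one on which $w/s^\kappa$ is close to $1$, and put
\[
M=X^{++}\cup(V'\setminus W).
\]

Changing the weight of the metric of $\varrho^*H$ by a small multiple of
$|w|^2$, cut off near the ramification divisor, makes its Chern form
positive. This form and $d\theta$ define $\eta$. Give
$K_{V'}=\varrho^*(K_V\otimes H^\kappa)$ the tensor product connection. On
$X^{++}$, subtract $2\pi i\kappa\theta$ from the chosen connection. On the
collar the two connections differ by the gauge transformation
$w/s^\kappa$, which has a logarithm and can be cut off. So they glue.
Properties (1)--(4) follow from the construction, if the change of weight
is small enough.

It remains to see that $M$ is simply connected. The manifold
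$V'\setminus W$ is simply connected, since $V'$ is obtained from it by
handles of index at least $n$. The Weinstein cobordisms, turned upside
down, also have handles of index at least $n$. A small Morse perturbation
of $\Phi$ is strictly psh on the fibers of $X$, so its Hessian has at
least $n-1$ positive eigenvalues at each critical point. Thus $M$ is
obtained from $V'\setminus W$ by handles of index at least $n-1\ge2$.
\end{proof}

By (1), $\sigma$ extends to a closed form on $M$ with integral class in
$H^2(M,L)$. For a large integer $C_2$, the form
\[
\omega=\sigma+C_2\eta
\]
is positive, hence symplectic. The $L_i$ are Lagrangian, the class of
$\omega$ in $H^2(M,L)$ is integral, and $\omega=\deg$ on $H_2(X,L')$.

\begin{lem}\label{out}
Let $u$ be a curve in $M$ which is not contained in $X$. Then
$c_1(u)\le-n$ if $u$ is a sphere, $\mu(u)\le-2n$ if $u$ is a disc, and the
index of $u$ is less than $-n$ if $u$ is a strip. Spheres in $X$ have
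$c_1=(3-n)d$, and discs in $X$ have $\mu=(3-n)d$.
\end{lem}

\begin{proof}
The forms $\eta$ and $\nu-n\eta$ are semipositive on $M$. If $u$ leaves
$X$, then $\int_u\eta$ is a positive integer, so $\int_u\nu\ge n$. The
real lines in $K_M$ along the $L_i$ are parallel. Therefore
$c_1=-\int\nu$ for spheres and $\mu=-2\int\nu$ for discs. The index of a
strip is $n-2\int\nu$ minus the sum of the angles of the short clockwise
rotations at its ends, divided by $\pi$. This proves the first assertion.
For curves in $X$ we have $\int\nu=(r-1)\chi_jd$, which gives the second.
\end{proof}

\section{Canonical models and Floer cohomology}

We compute with the tame structure $J$ constructed above. See \cite{Fu}
for the use of tame structures in the theory of \cite{FOOO}. In the
computation, every moduli space is either regular or of negative virtual
dimension.

\begin{thm}\label{main}
Let $\tau$ be a finite set of Wang tiles and let $n\ge3$ be odd. In each
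of the cases below, the closed simply connected manifold $(M,\omega)$ of
section 5 has the stated property for some tiling series $Z$ of $\tau$,
and $[\omega]\in H^2(M,L)$ is integral.

\noindent
(1) For $j=2$, the spheres $L_0,L_1$ are unobstructed, and
$\delta x_-=Z(T)x_+$, $\delta x_+=0$. The Floer cohomology does not depend
on the bounding cochains.

\noindent
(2) For $j=1$ and $n\ge5$, a canonical model of $L$ has
$\mathfrak m_0'(1)=Z(T)\,PD[S^1]$.

\noindent
(3) For $j=0$ and $n\ge5$, we have $\sum_{A\ne0}N_AT^{\omega(A)}=Z(T)$.
\end{thm}

\begin{proof}
(1) By Proposition \ref{curves} and Lemma \ref{out}, every nonconstant
disc or sphere has Maslov index at most $-2n$. Hence the chains defining
$\mathfrak m_0(1)$ have negative dimension, and $0$ is a bounding cochain
on each $L_i$.

A nonconstant strip either lies in $X$, runs from $x_-$ to $x_+$ and has
index $1$, or has index less than $-n$. In a broken strip, any two
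components of the first kind are separated by one of the second kind. So a
stable broken strip of positive index consists of a single strip in $X$,
without bubbles. Proposition \ref{curves} now gives the formula for
$\delta$.

In the canonical model $H^*(S^n)$, a bounding cochain is a multiple of the
class of a point. The homomorphism of \cite[\S3]{Can} takes it to the same
multiple of a point, because the higher terms have negative dimension.
Every bounding cochain is gauge equivalent to one of this form. A point
constraint lowers the dimension of a space of strips by $n-1$. So these
cochains do not change $\delta$.

(2) Discs in $X$ with $d=1$ have Maslov index $3-n$. All other nonconstant
stable discs have Maslov index at most $2(3-n)$. An operation
$\mathfrak m'_{k,\beta}$ of the canonical model takes inputs of positive
degree to degree at least $2-\mu(\beta)$. If $\mu(\beta)\le2(3-n)$, this
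is at least $2n-4>n$, so the result is zero.

A class with $\mu(\beta)=3-n$ is not a sum of two nonzero classes of
curves. In the sum over trees of \cite[\S3]{Can}, only the tree with one
interior vertex then contributes to $\mathfrak m'_{0,\beta}(1)$. Its
contribution is the class of the boundaries of the discs in class $\beta$.
Each of these boundaries represents $[S^1]$, and Proposition \ref{curves}
gives the formula.

(3) Spheres in $X$ with $d=1$ have $c_1=3-n<0$, and all other nonconstant
spheres have smaller Chern number. So they are the only nonconstant stable
maps of genus zero with nonnegative virtual dimension. Apply Proposition
\ref{curves} once more.
\end{proof}

To state the last result we specify the input of an algorithm. It consists
of a finite atlas of $M$, with programs which compute the transition maps,
the form $\omega$ and the Lagrangian embeddings, together with their
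derivatives, to any requested accuracy. We only allow inputs in which
distinct Lagrangian submanifolds are transversal and the class
$[\omega]\in H^2(M,L)$ is integral. By Moser's argument, sufficiently
close inputs of this kind are isomorphic. So the difficulty of testing two
real numbers for equality plays no role.

\begin{thm}\label{undec}
Fix an odd $n\ge3$ and consider such inputs with $M$ closed, simply
connected and of dimension $2n$. No algorithm decides whether the Floer
cohomology over $\Lambda_{nov}$ of two Lagrangian spheres vanishes. If
$n\ge5$, no algorithm decides whether a Lagrangian $S^1\times S^{n-1}$ is
unobstructed, and none decides whether the quantum product equals the cup
product.
\end{thm}

\begin{proof}
Given a Turing machine, take $\tau$ from Lemma \ref{wang}. Only squares
can be tiled, so there is no cancellation in $Z$. Thus $Z\ne0$ if and only
if the machine halts.

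For $j=2$, the Floer cohomology over $\Lambda_{nov}$ is zero if $Z\ne0$,
and has rank $2$ if $Z=0$.

For $j=1$, if $Z=0$ then $0$ is a bounding cochain. Suppose that $Z\ne0$,
with leading exponent $p^2$, and let $b$ have odd degree and positive
energy. The terms $\mathfrak m'_{k,0}(b,\dots,b)$ have degree $2$ or
degree greater than $n$, so they vanish. As above, the only other classes
which can contribute to the Maurer--Cartan equation are those of discs
with $d=1$. These have energy at least $p^2$. So every term containing $b$
has energy greater than $p^2$, and cannot cancel the leading term of
$\mathfrak m_0'(1)$. Hence $L$ is obstructed.

For $j=0$, if $Z=0$ then no nonconstant stable map of genus zero has
nonnegative virtual dimension, and the quantum product is the cup product.
If $Z\neq0$, the divisor axiom shows that the quantum part of
$\langle[\omega]*[\omega],[\omega]\rangle$ is $(T\,d/dT)^3Z\ne0$.

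It remains to produce an input from $\tau$ by an algorithm. The manifold
$X^+$ and its structures are computable. They are given by explicit
formulas, cutoff functions, primitives of exact forms and flows, and the
constants can be found by testing strict inequalities on compact sets.

The proof of Proposition \ref{cap} is not explicit, so we find $M$ by a
search. Regard $\sigma$ and $d\theta$ as Chern forms of line bundles with
connections on $X^+$. The first has a parallel section over $L$, and the
second is trivial with connection form $-2\pi i\theta$. Enlarge $X^+$ by a
collar and extend all structures over it. A candidate consists of a closed
manifold, an embedding of the enlarged $X^+$, an integer $\kappa\ge n$,
and extensions of $J$, of the two line bundles with their connections, and
of the connection in Proposition \ref{cap} (3).

Manifolds, maps, bundles and connections can be approximated in the
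$C^\infty$-topology by members of an effectively enumerable family. For
example, one can use polynomials with rational coefficients followed by
the retractions of tubular neighborhoods. A cutoff in the collar then
restores exact agreement with the given structures on $X^+$. The remaining
requirements are the strict inequalities (4) and the triviality of
$\pi_1(M)$. They survive approximation, and each can be confirmed in
finite time when it holds.

We test all candidates in parallel. By Proposition \ref{cap} the search
ends, and $C_2$ is then found in the same way. Our computations used only
the properties listed in Proposition \ref{cap}, so they apply to the
manifold found. An algorithm for any of the three questions would
therefore solve the halting problem.
\end{proof}

\begin{rem}
If the machine halts, the Floer cohomology of the two spheres over
$\Lambda_{0,nov}$ is $\Lambda_{0,nov}/T^{p^2}\Lambda_{0,nov}$, where $p$
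is at least the running time. So no computable function of the input
bounds the energy that must be examined. If we use a machine which
searches for a contradiction in ZFC, and ZFC is consistent, we obtain two
Lagrangian $3$-spheres whose Floer cohomology is nonzero, although ZFC
cannot prove this.
\end{rem}

\end{document}
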